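\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Bl}{\operatorname{Bl}}

\title[Nash's conjecture up to blow-ups]
{Nash's rationality conjecture up to real blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed connected smooth manifold becomes the real
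locus of a smooth projective rational variety after finitely many
blow-ups along smooth submanifolds.  The variety is obtained from
projective space by blowing up smooth complete intersections defined
over $\Q$.  Without the blow-ups, this is Nash's rationality
conjecture, which fails in every dimension greater than one.  With
them, it was known in dimension at most three.  Projective space may be
replaced by any smooth projective variety with nonempty connected real
locus.  The main step shows that every iterated smooth blow-up of a
real locus is dominated by an algebraic one, although its centers need
not be homologous to algebraic cycles.  Mikhalkin's theorem on blow-up
equivalence then gives the result.  It follows that the space of real
places of a function field over a countable subfield of $\R$ is
determined, up to homeomorphism, by the transcendence degree and the
number of connected components.
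\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Nash conjectured that every closed connected smooth manifold is the
real locus of a smooth projective rational variety \cite{Nash}.
Without rationality, this is the theorem of Nash and Tognoli
\cite{Nash,Tognoli}.  With rationality it is false.  Comessatti had
excluded orientable surfaces of genus at least two \cite{Comessatti},
Koll\'ar excluded most orientable three-manifolds \cite{KollarNash},
and Viterbo and Eliashberg excluded negatively curved manifolds in
every dimension at least three \cite{Kharlamov,EGH}.  The topological
analogue of the conjecture is true: any two closed connected manifolds
of the same dimension are related by blow-ups and blow-downs along
smooth submanifolds.  Akbulut--King \cite{AKrational} and
Benedetti--Marin \cite{BM} proved this in dimension three, and
Mikhalkin \cite{Mikhalkin} proved it in general.  A survey is given in
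\cite[Chapter~6]{Mangolte}.

Our aim is to bring Mikhalkin's theorem back into algebraic geometry.
His theorem shows that a closed connected $n$-manifold $M$ and $\RP^n$
have a common iterated blow-up.  Its centers are smooth submanifolds,
so it does not produce an algebraic variety.  In dimension three the
centers are points and circles, and Benedetti and Marin made them
algebraic on the way to a possibly singular rational model of $M$.  In
higher dimensions a center need not be homologous to an algebraic
cycle \cite{BD}.  This happens already in a rational fourfold; see
Example~\ref{ex:nonalgebraic}.

We get around this by enlarging the centers.  If the normal bundle of a
submanifold is trivial, then the union of the submanifold with a
parallel copy is cut out by global equations.  Such equations can be
approximated by polynomials.  The extra copy only adds one more blow-up
of $M$.  The difficulty is to obtain a suitable normal bundle using
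only blow-ups that can themselves be made algebraic.

The first tool is a marking: a group of real line bundles that will
remain algebraic.  Blowing up a complete intersection of sections of
marked line bundles adds one new line bundle, that of the whole
exceptional hypersurface.  The bundles of its individual components are
not added.  Any sequence of such blow-ups can be realized on a variety,
with smooth centers defined over the ground field.

The second tool is an induction on nested centers.  To simplify the
normal bundle of $Z$, we blow up zero sets of sections inside $Z$.
Each zero set must first be simplified and doubled in turn.  We always
place the second copy outside $Z$.  The marked line bundle of the whole
exceptional hypersurface then restricts to exactly the bundle by which
the normal bundle of $Z$ is twisted.

Together these give Theorem~\ref{thm:algebraization}.  For a smooth
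projective variety $Y$ over a subfield $k\subseteq\R$, and any iterated
smooth blow-up $N\to Y(\R)$, there is a sequence of algebraic blow-ups
$X\to Y$ such that $X(\R)$ is an iterated smooth blow-up of $N$.  Our
main result, Theorem~\ref{thm:main}, follows.  If $M$ is any closed
manifold with the same dimension and number of components as $Y(\R)$,
then there are sequences
\[
 \begin{aligned}
  X&=X_r\longrightarrow X_{r-1}\longrightarrow\cdots
       \longrightarrow X_0=Y,\\
  X(\R)&\cong M_s\longrightarrow M_{s-1}\longrightarrow\cdots
       \longrightarrow M_0=M.
 \end{aligned}
\]
The first consists of blow-ups along smooth complete intersections
defined over $k$.  The second consists of real blow-ups along smooth
submanifolds.  The case $Y=\PP^n_{\Q}$ is
Corollary~\ref{cor:nash}: \emph{Nash's conjecture holds in every
dimension after finitely many blow-ups of the manifold.}  The map
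$X(\R)\to M$ is smooth, and we do not claim that it is algebraic.  In
particular, we do not address the nonprojective form of the conjecture,
which Koll\'ar proved in dimension three \cite{KollarNonproj}.

Since $Y$ is arbitrary, the construction can be applied alternately to
two birational classes.  In the limit it compares their spaces of real
places.  Corollary~\ref{cor:places} shows that, for countable $k$, this
space is topologically homogeneous and depends only on the dimension
and the number of components of the real locus.

Recent work on algebraic approximation treats the complementary problem
of making a given submanifold algebraic.  Benoist proves that this is
possible below half the ambient dimension when the bordism class is
algebraic, and gives counterexamples outside that range
\cite{Benoist}.  Banecki proves that it is always possible in $\R^n$
\cite{BaneckiEmbedding}.  He also constructs a null-bordant submanifold
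of a compact nonsingular variety with no algebraic approximation, even
in a weak sense \cite{BaneckiInvariants}.  The positive results do not
cover centers of large dimension in a variety that has already been
blown up.  Our argument needs no hypothesis on the dimension, homology
class or normal bundle of a center.

Several devices in the proof are classical.  Approximation of defining
equations goes back to Seifert \cite{Seifert}, and the use of bounding
manifolds and doubles to Wallace and Tognoli \cite{Wallace,Tognoli}.
The interchange of nested or transverse blow-ups underlies the theory
of wonderful models \cite{DCP,Li}.  Splitting a bundle by blowing up
zero sets of sections is also standard, and smooth and algebraic
blow-ups are compared extensively in the work of Akbulut and King
\cite{AKbook}.  The new step is Proposition~\ref{prop:prepare}, which
combines splitting and doubling within a fixed birational class.

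Section~\ref{sec:towers} collects the facts about real blow-ups that we
use.  Section~\ref{sec:marked} introduces markings and proves the
approximation statement.  Section~\ref{sec:doubling} contains the
induction on nested centers, and Section~\ref{sec:models} proves the
main theorems.  We treat spaces of real places in
Section~\ref{sec:places} and end with examples.

\subsection*{Notations}

We fix a subfield $k\subseteq\R$.  A \emph{variety} is a smooth,
projective, geometrically integral $k$-scheme of positive dimension
with nonempty real locus.  A \emph{smooth complete intersection} of
codimension $c$ in a variety is a smooth subscheme of pure codimension
$c$ that is the scheme-theoretic intersection of $c$ very ample
divisors.

Manifolds are smooth, closed and of pure dimension, but may be
disconnected.  Submanifolds are closed and of pure dimension, and may
be empty.  The normal bundle of $C\subseteq M$ is $N_{C/M}$.  A
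\emph{regular zero set} is the zero set of a smooth section of a vector
bundle that is transverse to the zero section.  Each manifold carries
a fixed Riemannian metric.  Unless stated otherwise, closeness of maps
means uniform closeness.

\subsection*{Blow-up conventions}

Let $C\subset M$ have codimension $c\geq1$.  We write
$p:B(M,C)\to M$ for the real blow-up.  In coordinates $(x,w)$ with
$x\in\R^c$ and $C=\{x=0\}$, it is given by
\[
 \{(x,w,\ell):\ell\in\RP^{c-1},\ x\in\ell\}.
\]
Two systems of equations for $C$ differ locally by an invertible
matrix of smooth functions.  Hence these charts glue, and a
diffeomorphism of pairs lifts uniquely to the blow-ups.  The
exceptional hypersurface $E=p^{-1}(C)$ is the regular zero set of a
section $e$ of a real line bundle $\cO(E)$, whose dual is denoted by
$\cO(-E)$.  If $c=1$, then $p$ is the identity and $E=C$.  The
\emph{strict transform} $\widetilde S$ of a submanifold $S$ is the
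closure of $p^{-1}(S\setminus C)$.

A \emph{tower} is a finite composite of diffeomorphisms and maps of the
form $B(M,C)\to M$.  Each of these is a closed surjection with
connected fibers.  The inverse image of a connected open set under a
tower is therefore connected.  If $D$ is a smooth closed subscheme of
pure positive codimension in a variety $X$, then
\[
 (\Bl_DX)(\R)=B(X(\R),D(\R)),
\]
and $\cO(E)$ is the real line bundle associated with the exceptional
divisor.

\section{Towers of real blow-ups}\label{sec:towers}

We use Mikhalkin's theorem in the following form.

\begin{theorem}[Mikhalkin \cite{Mikhalkin}]\label{thm:mikhalkin}
Any two connected manifolds of the same dimension are the ends of a
finite sequence of manifolds in which, of any two consecutive terms,
one is diffeomorphic to a blow-up of the other along a submanifold.
\end{theorem}

The next lemma records how normal bundles and sections change under a
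blow-up along a smaller center.

\begin{lemma}\label{lem:twist}
Let $p:\widetilde P=B(P,C)\to P$ be a blow-up.  In
{\rm(1)--(3)}, let $C\subset S\subset P$ be submanifolds with
$\dim C<\dim S<\dim P$.
\begin{enumerate}
\item The strict transform $\widetilde S$ is a submanifold transverse
to $E$.  It is $B(S,C)$, with exceptional hypersurface
$E\cap\widetilde S$.
\item On $\widetilde S$ one has
$N_{\widetilde S/\widetilde P}\cong p^*N_{S/P}\otimes\cO(-E)$.
\item If $S$ is the regular zero set of a section $\sigma$ of a bundle
$V$, then $p^*\sigma/e$ is a smooth section of $p^*V\otimes\cO(-E)$
with regular zero set $\widetilde S$.
\item If $C$ is the regular zero set of a section $\sigma$ of a bundle
$V$, then $p^*\sigma/e$ is a nowhere vanishing smooth section of
$p^*V\otimes\cO(-E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose coordinates $(x,y,w)$ with $S=\{x=0\}$ and $C=\{x=y=0\}$.  In
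the chart of the blow-up where $E=\{y_j=0\}$, we have $x=y_jx'$ and
$\widetilde S=\{x'=0\}$.  The charts where $E=\{x_i=0\}$ do not meet
$\widetilde S$.  This proves (1).  In the first kind of chart, the map
$N_{\widetilde S/\widetilde P}\to p^*N_{S/P}$ induced by $dp$ is
multiplication by $y_j$.  Dividing it by $e$ gives (2).

In (3) we may write $\sigma=Ax$ near a point of $C$, with $A$ an
invertible matrix of smooth functions.  The divided section is $Ax'$
in the first kind of chart.  In the second kind it is $A(x/x_i)$,
which has no zero.  For (4), choose coordinates with $C=\{x=0\}$.  The
same calculation applies, and only the second kind of chart occurs.
\end{proof}

\begin{lemma}\label{lem:commute}
Let $C$ and $Z$ be submanifolds of positive codimension in $M$.
Suppose that each component of $C$ is either transverse to $Z$, or
contained in $Z$ and of smaller dimension.  Let
$\widetilde Z\subset B(M,C)$ be the strict transform.  Then there is a
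tower
\[
 B\bigl(B(M,C),\widetilde Z\bigr)\longrightarrow B(M,Z)
\]
commuting with the projections to $M$.
\end{lemma}

\begin{proof}
We show that the source is obtained from $B(M,Z)$ by blowing up the
components of the inverse image of $C$.  Both spaces contain
$M\setminus(C\cup Z)$ as a dense open subset.  It therefore suffices
to identify them locally over $M$.

In the transverse case, take coordinates
$(x,y,w)\in\R^a\times\R^b\times\R^d$ with $Z=\{x=0\}$ and
$C=\{y=0\}$.  Both spaces are $B(\R^a,0)\times B(\R^b,0)\times\R^d$.
Note that $\widetilde Z$ is the full inverse image of $Z$ in this case.

In the nested case, take $Z=\{x=0\}$ and $C=\{x=y=0\}$, and consider
\[
 \bigl\{(x,y,w,\ell,\lambda):
   (x,y)\in\ell\subseteq\lambda\oplus\R^b\bigr\},
\]
where $\ell$ is a line in $\R^a\oplus\R^b$ and $\lambda$ is a line in
$\R^a$.  Forgetting $\lambda$ exhibits this space as the blow-up of
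$B(M,C)$ along $\widetilde Z=\{\ell\subseteq\R^b\}$.  On the other
hand, $B(M,Z)$ is the total space of the bundle with fibers
$\lambda\oplus\R^b$ over $\RP^{a-1}\times\R^d$.  Its zero section is
the inverse image of $C$, and forgetting $\ell$ is the blow-up along
this zero section.
\end{proof}

\begin{lemma}\label{lem:basechange}
Let $q:M'\to M$ be a tower and let $Z\subset M$ have positive
codimension.  There are diffeomorphisms $h$ of $M$, arbitrarily close
to the identity, for which $Z'=(hq)^{-1}(Z)$ is a submanifold and there
is a tower $B(M',Z')\to B(M,Z)$ covering $hq$.
\end{lemma}

\begin{proof}
Write $q$ as $M_r\to\cdots\to M_0=M$, with $M_{i+1}=B(M_i,C_i)$, and
let $q_i:M_i\to M$ be the projection.  Composing the flows of finitely
many vector fields that span $TM$ gives a family of diffeomorphisms
$h_v$ such that $h_0$ is the identity and $v\mapsto h_v(x)$ is a
submersion for all $x$ and all small $v$.  By parametric
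transversality, for almost every small $v$ the maps $h_vq_i$ and their
restrictions to $C_i$ are transverse to $Z$.  Take $h=h_v$ and put
$Z_i=(hq_i)^{-1}(Z)$.

Each $Z_i$ is a submanifold, it is transverse to $C_i$, and its strict
transform is $Z_{i+1}$.  Lemma~\ref{lem:commute} gives towers
$B(M_{i+1},Z_{i+1})\to B(M_i,Z_i)$.  Compose them with the
diffeomorphism $B(M,Z_0)\to B(M,Z)$ induced by $h$.
\end{proof}

\begin{corollary}\label{cor:common}
Let $M$ and $M'$ be manifolds of the same dimension, with a bijection
between their sets of components.  There are a manifold $N$ and towers
$N\to M$ and $N\to M'$ that induce this bijection.
\end{corollary}

\begin{proof}
Work with one pair of components at a time, and follow the sequence of
Theorem~\ref{thm:mikhalkin}.  Suppose that $N$ has towers to the first
and to the current term.  If the next term is a blow-down of the
current one, compose with the blow-down map.  If it is a blow-up,
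replace $N$ by the manifold $B(N,Z')$ of Lemma~\ref{lem:basechange}.
\end{proof}

\section{Marked manifolds and algebraic centers}\label{sec:marked}

\begin{definition}\label{def:marking}
A \emph{marking} of a manifold $M$ is a subgroup $\Lambda$ of its group
of isomorphism classes of real line bundles.  A vector bundle on a
submanifold is \emph{split} if it is a direct sum, possibly empty, of
restrictions of members of $\Lambda$.

A nonempty submanifold $C$ is \emph{admissible} if it is the regular
zero set of a section of $L_1\oplus\cdots\oplus L_c$, with $c\geq2$
and $L_i\in\Lambda$.  We then mark $B(M,C)$ by the group generated by
$p^*\Lambda$ and $\cO(E)$.  An \emph{admissible tower} is a sequence of
such blow-ups of marked manifolds.
\end{definition}

Here $C$ must be the entire zero set, and $E$ is the entire exceptional
hypersurface.  A real line bundle on $X(\R)$ is called
\emph{algebraic} if it is isomorphic to the bundle $\cL(\R)$ associated
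with a line bundle $\cL$ on the $k$-variety $X$.

\begin{lemma}\label{lem:approx}
Let $X$ be a variety.  Let $C\subset X(\R)$ be a nonempty regular zero
set of a section of a sum of $c$ algebraic line bundles.  There are a
smooth complete intersection $D\subset X$ of codimension $c$, defined
over $k$, and a diffeomorphism $h$ of $X(\R)$ with $h(D(\R))=C$.  One
may require $h$ to be arbitrarily close to the identity.
\end{lemma}

\begin{proof}
Embed $X$ in $\PP^m$ and put $Q=x_0^2+\cdots+x_m^2$.  For a line bundle
$\cL$ on $X$, the real vector spaces
\[
 Q^{-d}\,H^0(X,\cL(2d))\otimes_k\R
\]
increase with $d$.  Their union is dense among the smooth sections of
$\cL(\R)$, in the $C^\infty$ topology.  Indeed, choose sections $t_j$
generating some $\cL(2d_0)$.  A partition of unity writes any smooth
section as $\sum f_jt_j/Q^{d_0}$, with smooth functions $f_j$.  The
functions $x_ax_b/Q$ embed $X(\R)$ in a Euclidean space.  By the
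Weierstrass theorem, polynomials in these functions approximate each
$f_j$ together with its derivatives.

Let $C$ be the zero set of $(s_1,\ldots,s_c)$, where $s_i$ is a section
of $\cL_i(\R)$.  Approximate each $s_i$ by $P_i/Q^d$, with $d$ so large
that all the bundles $\cL_i(2d)$ are very ample.  By Bertini's theorem,
there is a nonempty Zariski open set of tuples $(P_1,\ldots,P_c)$ whose
zero scheme is smooth of pure codimension $c$.  Since $\Q\subseteq k$,
its $k$-points are dense in the real vector space of all tuples.  We
may thus choose the tuple to be such a $k$-point.  Let $D$ be its zero
scheme.  If the approximation is sufficiently close, the isotopy
theorem for regular zero sets gives $h$.
\end{proof}

\begin{proposition}\label{prop:admissible}
Let $Y$ be a variety, give $Y(\R)$ the trivial marking, and let
$a:M'\to Y(\R)$ be an admissible tower.  There are a sequence
$\pi:X\to Y$ of blow-ups along smooth complete intersections defined
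over $k$, and a diffeomorphism $f:X(\R)\to M'$.  One may require $af$
to be arbitrarily close to $\pi$.
\end{proposition}

\begin{proof}
We use induction on the length, and prove in addition that $f$ pulls
back the marking of $M'$ to algebraic line bundles.  Length zero is
clear.  Let $M'=B(M_0,C)$, and suppose that $\pi_0:X_0\to Y$ and
$f_0:X_0(\R)\to M_0$ have been constructed for $a_0:M_0\to Y(\R)$.

Lemma~\ref{lem:approx} applies to $f_0^{-1}(C)$ and gives $D$ and $h$.
Let $\pi_1:X=\Bl_DX_0\to X_0$.  The diffeomorphism $f_0h$ carries
$D(\R)$ onto $C$, so it lifts to $f:X(\R)\to M'$.  We have
$af=a_0f_0h\pi_1$, which is close to $\pi_0\pi_1$.  The old marked
bundles remain algebraic, since $h$ is homotopic to the identity.  The
new one is associated with the exceptional divisor of $\pi_1$.
\end{proof}

\section{Nested centers and doubling}\label{sec:doubling}

In this section we consider triples $(M,\Lambda,Z)$, where
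$(M,\Lambda)$ is a marked manifold and $Z\subset M$ is a submanifold of
codimension at least two.

\subsection{Prepared submanifolds}

\begin{definition}
A submanifold $S\subseteq Z$, possibly equal to $Z$, is
\emph{prepared} if $N_{S/Z}$ is split and
\[
 N_{Z/M}|_S\cong\underline{\R}\oplus V
\]
with $V$ split.  Here $\underline{\R}$ is the trivial line bundle.
\end{definition}

\begin{lemma}\label{lem:double}
Let $S\subseteq Z$ be nonempty and prepared.  There is a submanifold
$S'\subset M\setminus Z$, diffeomorphic to $S$, such that $S\sqcup S'$
is admissible.
\end{lemma}

\begin{proof}
Let $c\geq2$ be the codimension of $S$ in $M$.  By hypothesis,
\[
 N_{S/M}\cong\underline{\R}\oplus U|_S,
 \qquad U=L_2\oplus\cdots\oplus L_c,\quad L_i\in\Lambda,
\]
and the first summand is nowhere tangent to $Z$.  Identify a tubular
neighborhood of $S$ with this bundle, with fiber coordinates $(t,u)$.
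On this neighborhood $U$ is isomorphic to the pull-back of $U|_S$.  We
may therefore regard $u$ as a section of $U$ there.

Since $S$ is compact and $\partial/\partial t$ is nowhere tangent to
$Z$ along $S$, the submanifold $S'=\{t=\delta,\ u=0\}$ misses $Z$ for
small $\delta>0$.  Choose a metric on $U$ and consider the compact set
\[
 K=\{t(t-\delta)+|u|^2\leq0\}.
\]
Let $s_1$ be a smooth function on $M$ that equals $t(t-\delta)+|u|^2$
near $K$ and is positive outside $K$.  Let $s'$ be a smooth section of
$U$ on $M$ that equals $u$ near $K$.  Every zero of $(s_1,s')$ lies in
$K$, so the zeros are the points with $u=0$ and $t\in\{0,\delta\}$.
The section is transverse to zero at these points.
\end{proof}

Let $C\subset Z$ be nonempty and prepared, with $\dim C<\dim Z$.  A
\emph{move at $C$} is the admissible blow-up
\[
 p:\widetilde M=B(M,C\sqcup C')\longrightarrow M
\]
given by Lemma~\ref{lem:double}.  It produces a new triple, with the
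marking of Definition~\ref{def:marking} and the strict transform
$\widetilde Z$.

Because $C'$ misses $Z$, the map $p$ agrees near $\widetilde Z$ with
the blow-up along $C$ alone.  Moreover, the only part of $E$ near
$\widetilde Z$ is the part over $C$.  Thus Lemma~\ref{lem:twist}
applies along $\widetilde Z$ with the \emph{marked} line bundle
$\cO(-E)$.

Let $S\subseteq Z$.  A finite sequence of moves is \emph{below $S$} if
each move takes place at a submanifold of the current strict transform
of $S$, of dimension less than $\dim S$.  Let
$\rho:\widetilde M\to M$ be the composite of such a sequence.  Define
its \emph{twist} $T$ to be the tensor product of the pull-backs to
$\widetilde M$ of the bundles $\cO(-E)$ of all the moves.  Then $T$ is
marked.  By Lemma~\ref{lem:twist}, on $\widetilde S$ we have
\begin{equation}\label{eq:twist}
 N_{\widetilde S/\widetilde Z}\cong\rho^*N_{S/Z}\otimes T,
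 \qquad
 N_{\widetilde Z/\widetilde M}|_{\widetilde S}
 \cong\rho^*(N_{Z/M}|_S)\otimes T.
\end{equation}
In particular, if one of these normal bundles is split, it stays split
under further moves below $S$.

\subsection{The induction on dimension}

\begin{proposition}\label{prop:prepare}
For every triple $(M,\Lambda,Z)$ and every submanifold $S\subseteq Z$,
there is a sequence of moves below $S$ after which the strict transform
of $S$ is prepared.
\end{proposition}

\begin{proof}
We use induction on $m=\dim S$, for all triples at once.  If $S$ is
empty or $m=0$, all bundles on $S$ are trivial and $S$ is prepared.
Let $m>0$.  We first prove the following assertion.
\begin{itemize}
\item[$(*)$] For every vector bundle $V$ of positive rank on $S$, there
is a sequence of moves below $S$, with composite $\rho$ and twist $T$,
such that $\rho^*V\otimes T$ has a nowhere vanishing section on
$\widetilde S$.
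\end{itemize}

Choose a section $\sigma$ of $V$ transverse to zero, and let
$C\subset S$ be its zero set.  If $C$ is empty, no move is needed.
Otherwise $\dim C<m$, and the induction hypothesis gives a sequence of
moves below $C$ that prepares $C$.  These moves are also below $S$.
At each of them, apply Lemma~\ref{lem:twist}(3) with the current strict
transform of $S$ as ambient manifold.  Pulling back the section and
dividing it by $e$ twists the bundle by $\cO(-E)$, and the new section
has the strict transform of $C$ as its regular zero set.

The strict transform of $C$ is now prepared, so we may make one more
move at it.  By Lemma~\ref{lem:twist}(4), the divided section then has
no zero.  This proves $(*)$, for every $m$-dimensional submanifold in
every triple.

The conclusion of $(*)$ gives $\rho^*V\cong T^{-1}\oplus V'$, where
$V'$ has smaller rank.  Repeating the argument with $V'$, we find that
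any bundle on $S$ has split pull-back after a sequence of moves below
$S$.  Apply this to $N_{S/Z}$ and then to $N_{Z/M}|_S$.  By
\eqref{eq:twist}, after renaming the strict transforms we may assume
that both bundles are split.

Write $N_{Z/M}|_S=L\oplus V$, with $L$ a line bundle and $V$ split.
Apply $(*)$ to $L$.  Formula~\eqref{eq:twist} gives
\[
 N_{\widetilde Z/\widetilde M}|_{\widetilde S}
 \cong(\rho^*L\otimes T)\oplus(\rho^*V\otimes T).
\]
The first summand is trivial, because it has a nowhere vanishing
section.  The second summand and $N_{\widetilde S/\widetilde Z}$ are
split.  Hence $\widetilde S$ is prepared.
\end{proof}

\begin{corollary}\label{cor:dominate}
Let $M$ be a marked manifold and let $r:B(M,Z)\to M$ be any blow-up.
There are an admissible tower $a:M'\to M$ and a tower
$q:M'\to B(M,Z)$ with $a=rq$.
\end{corollary}

\begin{proof}
If $Z$ is empty or has codimension one, then $r$ is the identity.
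Otherwise apply Proposition~\ref{prop:prepare} to $S=Z$.  This gives an
admissible tower $M_l\to\cdots\to M_0=M$, with strict transforms
$Z_j\subset M_j$, such that $Z_l$ is prepared.  The center in $M_j$ is
$C_j\sqc C_j'$, where $C_j\subset Z_j$ has smaller dimension and
$C_j'$ misses $Z_j$.  Lemma~\ref{lem:commute} gives towers
\[
 B(M_l,Z_l)\longrightarrow\cdots\longrightarrow
 B(M_1,Z_1)\longrightarrow B(M,Z)
\]
that commute with the projections to $M$.

By Lemma~\ref{lem:double}, there is an admissible submanifold
$Z_l\sqcup Z_l'$ of $M_l$.  Put $M'=B(M_l,Z_l\sqcup Z_l')$.  This is an
admissible tower over $M$.  It is also the blow-up of $B(M_l,Z_l)$
along $Z_l'$, which gives $q$.
\end{proof}

\section{Algebraic models of towers}\label{sec:models}

\begin{theorem}\label{thm:algebraization}
Let $Y$ be a variety over $k$, and let $p:N\to Y(\R)$ be a tower.
There are a sequence $\pi:X\to Y$ of blow-ups along smooth complete
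intersections defined over $k$, and a tower $q:X(\R)\to N$.  One may
require $pq$ to be arbitrarily close to $\pi$.
\end{theorem}

\begin{proof}
We use induction on the number of blow-ups in $p$.  If $p$ is a
diffeomorphism, take $X=Y$ and $q=p^{-1}$.  Otherwise we may write
$p=p_0r$, where $r:N=B(N_0,Z)\to N_0$ is a blow-up.  The induction
hypothesis gives $\pi_0:X_0\to Y$ and a tower $q_0:X_0(\R)\to N_0$,
with $p_0q_0$ close to $\pi_0$.

Compose $q_0$ with a diffeomorphism close to the identity, as in
Lemma~\ref{lem:basechange}.  Then $Z_0=q_0^{-1}(Z)$ is a submanifold.
Writing $r_0$ for its blow-up map, we obtain a tower
\[
 q':B(X_0(\R),Z_0)\longrightarrow N,\qquad rq'=q_0r_0.
\]
Give $X_0(\R)$ the trivial marking.  Corollary~\ref{cor:dominate} gives
an admissible tower $a:M'\to X_0(\R)$ and a tower
\[
 q'':M'\longrightarrow B(X_0(\R),Z_0),\qquad r_0q''=a.
\]
Finally, Proposition~\ref{prop:admissible} gives $\pi_1:X\to X_0$ and a
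diffeomorphism $f:X(\R)\to M'$, with $af$ close to $\pi_1$.

Put $\pi=\pi_0\pi_1$ and $q=q'q''f$.  Then $q$ is a tower and
$pq=p_0q_0af$.  This map is close to $p_0q_0\pi_1$, and hence to $\pi$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $Y$ be a variety over $k$.  Let $M$ be a closed smooth manifold
with the same dimension and the same number of components as $Y(\R)$.
There is a sequence $X\to Y$ of blow-ups along smooth complete
intersections defined over $k$ such that $X(\R)$ is diffeomorphic to an
iterated blow-up of $M$ along smooth submanifolds.  The induced
bijection between the components of $Y(\R)$ and of $M$ may be
prescribed.
\end{theorem}

\begin{proof}
Corollary~\ref{cor:common} gives towers $N\to Y(\R)$ and $N\to M$.
Apply Theorem~\ref{thm:algebraization} to the first, and compose
$X(\R)\to N$ with the second.  Sufficiently close maps induce the same
map on components, which gives the last assertion.
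\end{proof}

The hypotheses on $M$ are also necessary, since towers preserve the
dimension and the number of components.

\begin{corollary}\label{cor:nash}
Let $M$ be a closed connected smooth manifold of dimension $n\geq1$.
Some iterated blow-up of $M$ along smooth submanifolds is diffeomorphic
to the real locus of a smooth projective variety that is rational over
$\Q$.  This variety is obtained from $\PP^n_{\Q}$ by blow-ups along
smooth complete intersections.
\end{corollary}

\begin{proof}
Take $k=\Q$ and $Y=\PP^n$ in Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
One may instead fix $M=S^n$ and let $Y$ vary.  Every $n$-dimensional
variety with connected real locus is then birational, over its ground
field, to one whose real locus is an iterated smooth blow-up of the
sphere.  This includes varieties of general type.
\end{remark}

\section{Spaces of real places}\label{sec:places}

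In this section $k$ is countable.  Let $K$ be the function field of a
variety $Y$.  Let $\cM(K)$ be the set of places $K\to\R\cup\{\infty\}$
that restrict to the inclusion of $k$.  Give it the coarsest topology
for which evaluation at each element of $K$ is a continuous map to
$\RP^1$.  We use the standard identification
\begin{equation}\label{eq:places}
 \cM(K)=\varprojlim_X X(\R),
\end{equation}
where $X$ runs over the smooth projective models of $K$.  Indeed, a
place has a center on each model by properness.  Conversely, a
compatible family of real points assigns a value to $f\in K$, computed
on any model where $f$ is a morphism to $\PP^1$.  These constructions
are inverse, and the second is a continuous map from a compact space to
a Hausdorff space.

There are countably many models.  By Hironaka's theorem
\cite{Hironaka}, given two models, some sequence of blow-ups of the
first along smooth centers dominates the second.  Thus
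\eqref{eq:places} is the limit of a sequence of towers.  In particular,
the components of $\cM(K)$ correspond to those of $Y(\R)$.  For
rational function fields in two variables, the dimension theory of such
spaces is studied in \cite{Banakh}.

\begin{corollary}\label{cor:places}
Let $Y_0$ and $Y_1$ be varieties of the same dimension over a countable
field $k\subset\R$, with function fields $K_0$ and $K_1$.  The spaces
$\cM(K_0)$ and $\cM(K_1)$ are homeomorphic if and only if $Y_0(\R)$ and
$Y_1(\R)$ have the same number of components.  In that case a
homeomorphism can be chosen to take any given point of $\cM(K_0)$ to
any given point of $\cM(K_1)$.  In particular, each of these spaces is
topologically homogeneous.
\end{corollary}

\begin{proof}
The condition on components is necessary.  Assume that it holds, and
fix a place of each field.  We compare two inverse sequences by almost
commuting maps, following the method of Brown and Mioduszewski
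\cite{Brown,Mioduszewski}.

We construct models $X_j$, of $K_0$ for even $j$ and of $K_1$ for odd
$j$.  Put $A_j=X_j(\R)$, and let $\xi_j\in A_j$ be the center of the
chosen place.  We also construct towers $q_j:A_{j+1}\to A_j$ with
$q_j(\xi_{j+1})=\xi_j$, and morphisms of models $\pi_j:X_{j+2}\to X_j$.
A \emph{path from $A_j$} is a composite $w:A_j\to A_i$, with $i\leq j$,
of maps $q_l$ and $\pi_l$; the identity is allowed.  There are finitely
many of these, and we require
\begin{equation}\label{eq:almost}
 d(wq_jq_{j+1},w\pi_j)<2^{-j}
 \qquad\text{for every path $w$ from $A_j$.}
\end{equation}

Take $X_0=Y_0$.  Theorem~\ref{thm:main} gives $X_1$ and $q_0$ such that
$q_0(\xi_1)$ lies in the component of $\xi_0$.  After composing with a
diffeomorphism of $A_0$, we have $q_0(\xi_1)=\xi_0$.

Suppose that $q_j$ has been constructed, and choose a small connected
open neighborhood $U$ of $\xi_j$.  Theorem~\ref{thm:algebraization},
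applied to $q_j$, gives $X_{j+2}$, $\pi_j$ and $q_{j+1}$ with
$q_jq_{j+1}$ as close to $\pi_j$ as we wish.  In particular, we may
assume that $q_{j+1}(\xi_{j+2})$ lies in $q_j^{-1}(U)$.  This is a
connected open set containing $\xi_{j+1}$.  Compose $q_{j+1}$ with a
diffeomorphism supported in it, so that
$q_{j+1}(\xi_{j+2})=\xi_{j+1}$.  This changes $q_jq_{j+1}$ by at most
the diameter of $U$, so \eqref{eq:almost} can be achieved.  Finally,
blow up $X_{j+2}$ along smooth centers until it dominates the next
model in a fixed enumeration of the models of its function field.
Composing both $q_{j+1}$ and $\pi_j$ with this map preserves all the
conditions.

The even and the odd sequences are now cofinal.  Put
$A=\varprojlim(A_j,q_j)$.  Fix $\varepsilon\in\{0,1\}$, and let $j$ run
through the integers of parity $\varepsilon$.  Write $q_{ij}$ and
$\pi_{ij}$ for the composites $A_j\to A_i$ of maps $q_l$ only and of
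maps $\pi_l$ only; in the second case $i$ also has parity
$\varepsilon$.  For $x\in\cM(K_\varepsilon)$ and $z\in A$, set
\[
 F_i(x)=\lim_j q_{ij}(x_j),\qquad G_i(z)=\lim_j\pi_{ij}(z_j).
\]
By \eqref{eq:almost}, consecutive terms differ by less than $2^{-j}$.
The limits are therefore uniform, and they define continuous maps
$F:\cM(K_\varepsilon)\to A$ and $G:A\to\cM(K_\varepsilon)$.  Summing
\eqref{eq:almost} also gives, for every path $w$ from $A_j$,
\[
 d\bigl(wF_j(x),w(x_j)\bigr)\leq2^{1-j},\qquad
 d\bigl(wG_j(z),w(z_j)\bigr)\leq2^{1-j}.
\]
Take $w=\pi_{ij}$ in the first inequality and $w=q_{ij}$ in the second,
and let $j\to\infty$.  It follows that $F$ and $G$ are inverse.  Thus
both spaces of places are homeomorphic to $A$, and both chosen places
map to the point $(\xi_j)_{j\geq0}$.
\end{proof}

\section{Examples}

We first look at low dimensions, where some blow-ups are already
necessary.  We then exhibit a center in a rational variety that cannot
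be approximated without being enlarged.

\begin{example}
An orientable surface $\Sigma_g$ with $g\geq2$ is not the real locus of
a rational surface \cite{Comessatti}.  Its blow-up at one point is the
connected sum of $2g+1$ copies of $\RP^2$.  This is the real locus of
the blow-up of $\PP^2$ at $2g$ rational points.

In dimension three, blowing up points does not suffice.  If $M$ is
orientable, then so is $M\#\RP^3\#\cdots\#\RP^3$.  Koll\'ar's
classification \cite{KollarNash} and uniqueness of prime decompositions
exclude all these manifolds, for all but finitely many orientable
hyperbolic $M$.  Centers of positive dimension are therefore needed in
Corollary~\ref{cor:nash}.
\end{example}

\begin{example}
Let $Z$ be a circle with nonorientable normal bundle in a trivially
marked three-manifold $M$.  Then $N_{Z/M}\cong\underline{\R}\oplus\mu$,
where $\mu$ is the M\"obius bundle, so $Z$ is not prepared.  A move at
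a point of $Z$ blows up that point and one point outside $Z$.  The new
marked bundle restricts to $\mu$ on $\widetilde Z$.  By
\eqref{eq:twist}, the new normal bundle is $\mu\oplus\underline{\R}$,
and $\widetilde Z$ is prepared.  Had both points been chosen on $Z$,
the new marked bundle would have restricted trivially, and nothing
would have been gained.
\end{example}

\begin{example}\label{ex:nonalgebraic}
Let $k=\R$, let $C\subset\PP^4$ be a smooth geometrically irreducible
curve with two real components, and put $Y=\Bl_C\PP^4$.  The real
exceptional hypersurface is $E_1\sqcup E_2$, where each $E_i$ is an
$\RP^2$-bundle over a circle.  Let $P_i\subset E_i$ be a fiber, and let
$Z\subset E_1$ be a subbundle with fiber $\RP^1$.

The normal bundle of $E_1$ is nontrivial on the line $Z\cap P_1$.  The
mod $2$ intersection numbers in $Y(\R)$ are therefore
\[
 Z\cdot P_1=1,\qquad Z\cdot P_2=0.
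\]
The complexifications of $P_1$ and $P_2$ are algebraically equivalent,
and real and complex intersection numbers of real algebraic cycles
agree modulo $2$.  Hence $Z$ is not homologous to an algebraic cycle.
Nevertheless, by Theorem~\ref{thm:algebraization}, an iterated blow-up
of $B(Y(\R),Z)$ is the real locus of a smooth projective rational
fourfold.
\end{example}

\end{document}
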